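\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PosSLP}{\mathsf{PosSLP}}
\newcommand{\PS}{\mathsf{P}^{\PosSLP}}
\newcommand{\ES}{\mathsf{EXP}^{\PosSLP}}
\newcommand{\EXPTIME}{\mathsf{EXPTIME}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\EXPSPACE}{\mathsf{EXPSPACE}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\up}[1]{[#1{\uparrow}]}
\newcommand{\val}{\mathrm{val}}
\newcommand{\poly}{\mathrm{poly}}

\title{The Exact Complexity of Checking Temporal Properties\\ of Recursive Probabilistic Programs}
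\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Probabilistic pushdown automata model programs that combine coin flips with recursion, and the logic CaRet specifies how their calls and returns interact.
The known procedures for checking such a model against CaRet are doubly exponential.
We determine the complexity of this problem: almost-sure satisfaction is $\EXPTIME$-complete, and comparing the satisfaction probability with a rational is complete for exponential time with a $\PosSLP$ oracle.
The latter also holds for B\"uchi visibly pushdown automata and for LTL.
For deterministic and for unambiguous automata, both questions are polynomial-time equivalent to $\PosSLP$.
The main tool is an algorithm that computes exponentially many digits of the least solution of an arbitrary monotone polynomial system with polynomially many arithmetic operations.
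It also shows that the termination problem of probabilistic pushdown automata is equivalent to $\PosSLP$.
\end{abstract}

\section{Introduction}

A recursive program with finite data and random choices can be modeled as a \emph{probabilistic pushdown automaton} (pPDA)~\cite{EKM04,EY09}.
Many requirements on such a program relate a call to its matching return, or inspect the call stack.
They are not $\omega$-regular, but they are \emph{$\omega$-visibly pushdown languages} ($\omega$-VPL)~\cite{AM04} and can often be written in the logic CaRet~\cite{AEM04}.

Winkler, Gehnen and Katoen~\cite{WGK23} proved that probabilistic \emph{visibly} pushdown automata (pVPA) can be model checked against all $\omega$-VPL.
Their procedure determinizes the specification and passes the resulting equations to a decision procedure for the existential theory of the reals (ETR).
They conjectured that their doubly exponential bounds for CaRet are not tight.
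We confirm this, and show that both determinization and the ETR can be dispensed with.

\paragraph{Motivating example.}
Let procedure $P_0$ diverge with probability $\delta$ and return otherwise.
For $1\le j\le n$, let $P_j$ flip a fair coin and then call either $P_{j-1}$ once or itself twice.
The termination probabilities form the least solution of
\[
x_0=1-\delta,\qquad x_j=\tfrac12x_{j-1}+\tfrac12x_j^2,
\]
so $x_n=1-\delta^{1/2^n}$.
The first digit of $x_n$ thus depends on about $2^n$ digits of $x_0$.
Newton's method gains only one bit per iteration near a double root, and it needs exponentially many iterations on systems of this kind~\cite{EKL10}.
Here, $n$ square roots give the answer.
This shortcut is no longer available if, say, $P_0$ may call $P_n$, or if the procedures use many auxiliary variables.
We show that solving univariate quadratic equations, in a suitable iteration, nevertheless suffices for \emph{every} system.

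\paragraph{Contributions.}
The problem $\PosSLP$ asks whether a circuit over $\{0,1,+,-,\times\}$ computes a positive integer.
The class $\PS$ captures polynomial time with unit-cost rational arithmetic and lies in the counting hierarchy, hence in $\PSPACE$~\cite{ABKM09}.
The class $\ES\subseteq\EXPSPACE$ is exponential time with the same oracle, where queries may be exponentially long.
Our main result is as follows.

\begin{theorem}\label{thm:main}
Qualitative and quantitative model checking of pVPA are complete, under polynomial-time many-one reductions, for the classes in Table~\ref{tab:res}.
\end{theorem}

\begin{table}[t]
\centering
\caption{Completeness results, with the upper bounds that follow from~\cite{WGK23} in parentheses. The qualitative entry for B\"uchi VPA is due to~\cite{WGK23}.}
\label{tab:res}
\medskip
\begin{tabular}{lllll}
\toprule
\emph{Specification} & \multicolumn{2}{l}{\emph{qualitative}} & \multicolumn{2}{l}{\emph{quantitative}}\\
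\midrule
Stair-parity DVPA & $\PS$ & ($\PSPACE$) & $\PS$ & ($\PSPACE$)\\
Unambiguous B\"uchi VPA & $\PS$ & ($\EXPTIME$) & $\PS$ & ($\EXPSPACE$)\\
B\"uchi VPA & $\EXPTIME$ & ($\EXPTIME$) & $\ES$ & ($\EXPSPACE$)\\
CaRet formula & $\EXPTIME$ & ($\mathsf{2EXPTIME}$) & $\ES$ & ($\mathsf{2EXPSPACE}$)\\
\bottomrule
\end{tabular}
\end{table}

The lower bounds already hold for reachability in the first two rows, for finite-state B\"uchi automata in the third, and for LTL in the fourth.
We therefore also obtain the exact complexity of the quantitative problems for these classical specifications, which were placed in $\EXPSPACE$ in~\cite{EY12}.

\paragraph{Techniques and tools.}
The upper bounds rest on three ingredients.
First, we solve monotone polynomial systems by a variant of Newton's method that retains the quadratic term in one \emph{pivot} direction, and takes the best result over all pivots.
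The analysis grows a set of well-conditioned variables, one variable at a time.
The errors in the remaining variables contract on a logarithmic scale until one of them can join the set.
Second, we express the acceptance probability of an unambiguous automaton through the second moments of its numbers of runs.
For the qualitative problem, these irrational moments can be replaced by small rationals.
Third, CaRet translates into unambiguous automata of singly exponential size.

\paragraph{Related work.}
Etessami and Yannakakis~\cite{EY09} applied Newton's method to monotone systems, and proved that the termination problem of pPDA is $\PosSLP$-hard and in $\PSPACE$.
The convergence of the method was analyzed in~\cite{EKL10,SEY15}; the general bounds are exponential.
A $\PS$ bound was known for the systems arising from branching processes, that is, stateless pPDA~\cite{ESY12}.
We are not aware of one for general systems.
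Our Lemma~\ref{lem:newton} is a form of the cone-vector arguments in~\cite{EKL10,ESY12}.
Two recent preprints place the ETR in the counting hierarchy~\cite{Mei26,Ope26}, which would lower the space bounds of~\cite{WGK23} accordingly.
We do not use them, and our lower bounds show that any further improvement of our bounds would be a result about $\PosSLP$.

For LTL, qualitative model checking of pPDA is $\EXPTIME$-complete~\cite{EY12}.
Pontiggia, Bartocci and Chiari~\cite{PBC26} use separated automata to obtain $\EXPTIME$ and $\EXPSPACE$ bounds for a future fragment of the logic POTL.
That fragment is not known to subsume CaRet, for which they list the bounds of~\cite{WGK23} as the best available.
Unambiguous finite-state specifications of recursive systems are considered in~\cite{BLW13}.
Our treatment of recurrent components follows the work of Baier et al.~\cite{BKKMW} on finite Markov chains, with second moments in place of their cuts.
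Linear spans were used in that setting by Kiefer and Widdershoven~\cite{KW19}.
The decomposition of runs at steps is from~\cite{EKM04,WGK23}.

\paragraph{Paper structure.}
Section~\ref{sec:prelim} fixes notation.
Section~\ref{sec:mps} treats monotone systems, and Section~\ref{sec:unamb} unambiguous automata.
The other specifications follow in Section~\ref{sec:caret}, and the lower bounds in Section~\ref{sec:lower}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Visibly Pushdown Languages}

The alphabet is partitioned into call, internal and return letters.
A \emph{visibly pushdown automaton} (VPA) is a pushdown automaton with one initial state that pushes one symbol on each call letter, ignores the stack on each internal letter, and reads and pops the top symbol on each return letter.
The bottom symbol $\bot$ can be read but is never pushed or removed.
A \emph{B\"uchi VPA} accepts an infinite word if some run visits accepting states infinitely often.
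The languages of these automata are the $\omega$-VPL.
A B\"uchi VPA is \emph{unambiguous} if no word has two accepting runs.

A position of a run is a \emph{step} if the stack height never afterwards falls below its height at that position.
A \emph{stair-parity DVPA} is a deterministic VPA whose states have priorities in $\mathbb N$.
It accepts if the least priority seen at infinitely many steps is even.

\begin{fact}[{\cite[Theorem 1]{LMS04}}]\label{fact:det}
A B\"uchi VPA can be converted in exponential time into an equivalent stair-parity DVPA.
\end{fact}

CaRet extends LTL by next and until operators along \emph{abstract} paths, which jump from calls to their matching returns, and along \emph{caller} paths, which descend the call stack; see~\cite[Section 2.3]{WGK23}.
We need only two properties.
The logic has finitely many connectives, each evaluated from the call/return structure of the word and the truth values of its arguments at all positions.
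Moreover:

\begin{fact}[\cite{AEM04,AAB07}]\label{fact:caret}
Every CaRet formula defines an $\omega$-VPL.
\end{fact}

\subsection{Probabilistic Visibly Pushdown Automata}

We use the model of~\cite{WGK23}.
A pVPA $\Delta$ has a finite set $Q$ of call, internal and return states, each labeled by a letter of the same type, and starts in the configuration $q_0\bot$.
A call state draws a successor and a symbol to push.
An internal state draws a successor.
A return state draws a successor from a distribution that depends on the top symbol, and pops that symbol unless it is $\bot$.
All probabilities are rationals given in binary.
The \emph{quantitative} problem asks whether the label sequence of a random run satisfies a given specification with probability at least a given rational $\theta$.
The \emph{qualitative} problem is the case $\theta=1$.

For $Z\ne\bot$, the \emph{return probability} $[qZ{\downarrow}q']$ is the probability that the first bottom configuration reached from $qZ\bot$ is $q'\bot$.
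The \emph{diverge probability} $\up q=1-\sum_{q'}[qZ{\downarrow}q']$ does not depend on $Z$.

\subsection{Monotone Systems and Arithmetic Algorithms}

A \emph{monotone polynomial system} (MPS) is a system $x=f(x)$ in $n$ variables with
\[
f(x)=c+Ax+B(x,x),
\]
where $B$ is symmetric and bilinear and all coefficients are non-negative.
Higher degrees can be removed with auxiliary variables.
The \emph{least fixed point} (LFP) is $\lim_j f^j(0)$, and $f$ is \emph{feasible} if it is finite.
The zero coordinates of the LFP can be found in polynomial time, and the return probabilities of a pPDA are the LFP of a rational MPS of polynomial size~\cite{EKM04,EY09}.
Vector inequalities are componentwise, and a scalar in such an inequality stands for a constant vector.
We write $\rho$ for the spectral radius and $\log$ for $\log_2$.

An \emph{arithmetic algorithm} is a Turing machine with additional real registers.
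It can load $0$ and $1$, apply $+,-,\times,\div$, and test signs, all at unit cost.

\begin{fact}[\cite{ABKM09}]\label{fact:abkm}
Polynomial-time arithmetic algorithms decide exactly the languages in $\PS$.
\end{fact}

The next fact follows from the degree and coefficient bounds for quantifier elimination, together with Cauchy's bound on roots.

\begin{fact}[\cite{Ren92,BPR06}]\label{fact:sep}
For each $b$ there is a polynomial $p$ with the following property.
If a real $a\neq0$ is defined by a first-order formula over $(\mathbb R,+,\cdot,\le)$ of length $s$ with at most $b$ quantifier blocks, then $2^{-2^{p(s)}}\le|a|\le2^{2^{p(s)}}$.
\end{fact}

\section{Solving Monotone Polynomial Systems}\label{sec:mps}

Until Section~\ref{sec:mpsmain}, let $f$ be an MPS with real coefficients and LFP $\mu$.
Put $M=f'(\mu)$, and assume that for some $K\ge2^{10}$,
\begin{equation}\label{eq:H}
\text{all entries of $c,A,B$ are at least $1/K$},\qquad \mu\le K,\qquad \rho(M)<1.
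\end{equation}
No lower bound on $1-\rho(M)$ is assumed.
Note that \eqref{eq:H} remains true if $K$ is increased.

\subsection{Pivot Steps}

Call $x$ \emph{admissible} if $0\le x\le\mu$ and $x\le f(x)$.
The \emph{restriction of $f$ to $U$ at $x$} is the MPS in the variables $U$ obtained by freezing all other variables at their values in an admissible $x$.
Its points are identified with full vectors that agree with $x$ outside $U$.
It has at most one fixed point below $\mu$, because the difference $d$ of two such points satisfies $|d|\le M|d|$.
Iterating the restriction from $x$ yields such a fixed point.
Hence its LFP $\nu$ satisfies $x\le\nu\le\mu$.

\begin{definition}[Pivot step]
Let $x$ be admissible, $r=f(x)-x$ and $J=f'(x)$.
The \emph{step with pivot $i$} leads from $x$ to $x+v$, where $(u,v)$ is the least non-negative solution of
\begin{equation}\label{eq:pivot}
u_i=v_i,\qquad u_j=(r+Ju)_j\quad(j\ne i),\qquad v=r+Jv+B(u,u).
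\end{equation}
Let $\Phi(x)$ be the componentwise maximum of the results over all pivots $i$.
\end{definition}

The error $y=\mu-x$ satisfies $y=r+Jy+B(y,y)$.
Thus $(y,y)$ is a pre-fixed point of the monotone system \eqref{eq:pivot}, and the least solution exists and lies below it.
The vector $v-u$ vanishes at $i$ and equals $J(v-u)+B(u,u)$ elsewhere.
As $\rho(J)<1$, we get
\[
0\le u\le v\le y,\qquad f(x+v)-(x+v)=B(v,v)-B(u,u)\ge0.
\]
So $x+v$ is admissible, and so is $\Phi(x)\ge x$ by monotonicity of $f$.

To compute the step, treat $t=u_i$ as a parameter.
Solving linear systems expresses $u$ as an affine function of $t$, and $v$ as a quadratic one, both with non-negative coefficients.
It remains to find the least non-negative root of $t=v_i(t)$.
Hence $\Phi$ costs $O(n^4)$ arithmetic operations and $n$ square roots.

\begin{theorem}\label{thm:conv}
Assume \eqref{eq:H} and let $0<\varepsilon\le1/4$.
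Then $\mu-\varepsilon\le\Phi^k(0)\le\mu$ for some
\[
k=O\bigl(n^2(n+\log\log K)^2+\log\log(1/\varepsilon)\bigr).
\]
\end{theorem}

The proof occupies the text up to Section~\ref{sec:mpsmain}.
Pivot steps can also be taken in a restriction, with $\nu$ in place of $\mu$, and the resulting points are admissible for $f$.
The first lemma allows us to analyze any convenient sequence of such steps instead of $\Phi$.

\begin{lemma}\label{lem:compare}
If $x\le x'$ are admissible, then every pivot step from $x$, in any restriction at $x$, leads to a point below $\Phi(x')$.
\end{lemma}
\begin{proof}
Let $(u',v')$ solve \eqref{eq:pivot} at $x'$ with the same pivot $i$.
Put $d=x'-x$, $\hat u=d+u'$ and $\hat v=d+v'$.
At $x'$, the vector $r$ becomes $r+Jd+B(d,d)-d$, and $J$ becomes $J+2B(d,\cdot)$.
Therefore $\hat u_i=\hat v_i$, $\hat u_j\ge(r+J\hat u)_j$ for $j\neq i$, and
\[
\hat v=r+J\hat v+B(d,d)+2B(d,v')+B(u',u')\ge r+J\hat v+B(\hat u,\hat u).
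\]
So $(\hat u,\hat v)$ is a pre-fixed point of \eqref{eq:pivot} at $x$.
Dropping the frozen coordinates preserves this, and the least solution lies below every pre-fixed point.
\end{proof}

\begin{lemma}\label{lem:newton}
Consider a restriction with LFP $\nu$ and Jacobian $N$ at $\nu$, and index all vectors by its variables.
Let $\beta\in\{0,1\}$, $\lambda>0$ and $q\ge0$ satisfy $(I-N)q\ge\beta B(q,q)$.
If the current error $e=\nu-x$ is at most $\lambda q$, then the error after any pivot step is at most $\frac{\lambda^2}{\beta+2\lambda}\,q$.
\end{lemma}
\begin{proof}
Since $v\ge(I-J)^{-1}r$, the new error is at most $(I-J)^{-1}B(e,e)$.
Furthermore,
\[
(I-J)q=(I-N)q+2B(e,q)\ge(\beta/\lambda^2+2/\lambda)\,B(e,e).\qedhere
\]
\end{proof}

For $\beta=0$ the step halves $\lambda$, and for $\beta=1$ it squares $1+1/\lambda$.

\subsection{Certificates}

The following notion says that the variables in a set $S$ are well-conditioned on the scale of the current error.
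It is used only in the analysis.

\begin{definition}[Certificate]
A \emph{$K$-certificate} for an admissible $x$ is a triple $(S,w,C)$ with $S\subsetneq\{1,\dots,n\}$, $C\ge1$, and
\[
1/K\le w\le\mu,\qquad f_j(\mu+w)\le\mu_j+w_j\quad(j\in S),\qquad \mu-x\le Cw.
\]
\end{definition}

A certificate stays valid as $x$ increases, and $(\emptyset,\mu,1)$ is a certificate for $0$.
Fix a certificate and let $R$ be the complement of $S$.
For $\xi\in\mathbb R_{\ge0}^R$, let $X(\xi)$ be the least non-negative vector with $X_R=\xi$ and $X_S=f_S(X)$.
Put $F(\xi)=f(X(\xi))$, so that $F_S=X_S$.

Both $X$ and $F$ are power series in $\xi$ with non-negative coefficients, being limits of the usual polynomial iterates.
In particular, all their derivatives are monotone.
We have $X(\mu_R)=\mu$ and $X(\mu_R+w_R)\le\mu+w$.
Hence $F(\mu_R+w_R)\le f(2\mu)\le4K$.
Put
\[
D=5\log K,\qquad \hat w=w_R/(4D)\ge K^{-2}.
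\]

\begin{lemma}\label{lem:reg}
Let $P$ be a first or second partial derivative of some $F_j$.
\begin{enumerate}
\item[(a)] $1/K\le P(\xi)\le K^4$ for $0\le\xi\le\mu_R+w_R/2$.
\item[(b)] $P(\mu_R+\hat w)\le2P(\mu_R)$ and $P(\mu_R-\hat w)\ge P(\mu_R)/2$.
\item[(c)] $\partial_iP(\xi)\le(D/\tau)P(\xi)$ if $0\le\xi\le\mu_R$ and $0<\tau\le\min(\xi_i,w_i/2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The lower bound in (a) follows from the chain rule and the lower bounds on $A$ and $B$.
For the upper bound, expand $F_j(\xi+w_R/2)\le4K$ around $\xi$.
All terms are non-negative, so $P(\xi)\le32K^3\le K^4$.

Now let $\xi\le\mu_R$ and $0\le d\le\min(\xi,w_R/2)$.
Then $\phi(s)=P(\xi-d+sd)$ is a power series with non-negative coefficients, so $\log\phi$ is a convex function of $\log s$.
By (a), $\phi(2)\le2^D\phi(1)$.
Convexity gives $\phi(s)\le s^D\phi(1)$ on $[1,2]$ and $\phi(s)\ge s^D\phi(1)$ on $(0,1]$, and so $\phi'(1)\le D\phi(1)$.
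For (b), take $\xi=\mu_R$, $d=w_R/2$ and $s=1\pm1/(2D)$.
For (c), take $d=\tau\one_i$, where $\one_i$ is the $i$-th unit vector.
\end{proof}

\subsection{Solving for One More Variable}

The iteration quickly solves the equations of $S$ together with any single further equation, however ill-conditioned that one is.

\begin{lemma}\label{lem:onemore}
Let $(S,w,C)$ be a $K$-certificate for $x$, let $i\in R$, and let $\nu$ be the LFP of the restriction to $S\cup\{i\}$ at $x$.
For $0<\varepsilon\le1/K$, we have $\Phi^k(x)\ge\nu-\varepsilon$ after $k=O(\log C+\log\log(1/\varepsilon))$ iterations.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:compare}, it suffices to reach $\nu-\varepsilon$ by steps in restrictions.

\textbf{Step 1.}
If $S\neq\emptyset$, take steps in the restriction to $S$, whose LFP is $X(x_R)$.
The certificate gives $((I-M)w)_S\ge B(w,w)_S$.
So Lemma~\ref{lem:newton} applies with $q=w_S$, $\beta=1$ and $\lambda=C$.
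After $O(\log C+\log\log K)$ steps we are above $X(x_R)-K^{-3}$.

\textbf{Step 2.}
From now on we work in the restriction to $S\cup\{i\}$, and index vectors by this set.
Let $N$ be the Jacobian at $\nu=X(\nu_R)$, and let $h=\partial_iX(\nu_R)$.
Then
\[
h_i=1,\qquad h_S=(Nh)_S,\qquad 1/K\le h\le K^4.
\]
As $\rho(N)<1$, we have $(Nh)_i<1$, and so $(I-N)h\ge0$.

Put $\tau=\min(\nu_i,w_i/2)$ and $\gamma=D/\tau$.
Then $\tau\ge K^{-2}$ and $\nu_i-x_i\le2C\tau$.
Monotonicity of $\partial_iX$ gives $\nu-X(x_R)\le(\nu_i-x_i)h$.
The error after Step 1 is thus at most $th$, where $t=3C\tau$.
By Lemma~\ref{lem:newton} with $q=h$ and $\beta=0$, another $O(\log(CD))$ steps achieve such a bound with $\gamma t\le1/16$.

\textbf{Step 3.}
Let $G$ be the operator that applies $(I-N_{SS})^{-1}$ to the $S$-coordinates and sets coordinate $i$ to zero.
Differentiating $X_S=f_S(X)$ twice gives $\partial_i^2X(\nu_R)=2GB(h,h)$.
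Hence Lemma~\ref{lem:reg}(c) yields
\[
GB(h,h)\le\gamma h.
\]
Suppose that the current error satisfies $e\le th$ with $\gamma t\le1/16$, and take the step with pivot $i$.
Let $e'=e-v$ be the new error and put $p=e-u$, so that $0\le e'\le p\le e$.
We use the identities $e=r+Je+B(e,e)$ and $J=N-2B(e,\cdot)$.

On $S$ we have $p=Np+B(e,e)-2B(e,p)$.
Consequently $p-p_ih=G(B(e,e)-2B(e,p))$, and
\begin{equation}\label{eq:p}
|p-p_ih|\le GB(e,e)\le\gamma t^2h.
\end{equation}
The vector $v-u$ vanishes at $i$ and equals $J(v-u)+B(u,u)$ on $S$, so also $v-u\le GB(e,e)\le\gamma t^2h$.
Next, $e'=Je'+B(e,e)-B(u,u)$ can be rewritten as
\[
(I-N)e'+B(p,p)=2B(e,v-u)\le2\gamma t^3B(h,h).
\]
Multiply by the positive row vector $\ell=(1,\dots,1)(I-N)^{-1}$ to get $\ell B(p,p)\le2\gamma t^3\,\ell B(h,h)$.
Here $\ell B(h,h)>0$.
The lower bound on $p$ in \eqref{eq:p} now implies $p_i\le\gamma t^2+\sqrt{2\gamma t^3}$.
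The upper bound in \eqref{eq:p} then gives
\[
e'\le p\le\bigl(2\gamma t^2+\sqrt{2\gamma t^3}\bigr)h\le2\sqrt\gamma\,t^{3/2}\,h.
\]
Each step therefore raises $4\gamma t\le1/4$ to the power $3/2$.
Since $h\le K^4$ and $1/\gamma\le K$, the error is at most $\varepsilon$ after $O(\log\log(1/\varepsilon))$ such steps.
\end{proof}

\subsection{Extending a Certificate}

\begin{lemma}\label{lem:extend}
Let $(S,w,C)$ be a $K$-certificate for $x$ with $|R|\ge2$.
After
\[
O\bigl(\log\log K\cdot(\log C+\log\log K)\bigr)
\]
iterations of $\Phi$, the current point has a $K^7$-certificate $(S\cup\{i\},w',608DC)$ for some $i\in R$.
\end{lemma}
\begin{proof}
Put $H=X'(\mu_R)$, $T=F'(\mu_R)=MH$, $b_i=\partial_i^2F_i(\mu_R)$ and $\hat C=4DC$.
For a vector $z$, write $\sigma_i(z)=\sum_{k\in R\setminus\{i\}}T_{ik}z_k$.
If $z\in\mathbb R^R_{\ge0}$ is non-zero, then
\begin{equation}\label{eq:perron}
(Tz)_i<z_i\quad\text{for some }i\in R,
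\end{equation}
since otherwise $M(Hz)\ge Hz$, contradicting $\rho(M)<1$.
In particular, $T_{ii}<1$ for all $i\in R$.

Choose $z\in\mathbb R^R$ with $z\ge K^{-5}$ and
\begin{equation}\label{eq:z}
z_i=\min\Bigl(\hat w_i,\ \sqrt{\sigma_i(z)/b_i}\Bigr)\qquad(i\in R).
\end{equation}
Such a $z$ exists because the right-hand side is monotone and, by Lemma~\ref{lem:reg}(a), maps the box $[K^{-5},\hat w]$ into itself.
The same lemma gives $Hz\ge K^{-6}$.

\textbf{Step 1: the error contracts to the scale of $z$.}
A \emph{round} consists of the iterations provided by Lemma~\ref{lem:onemore} for $\varepsilon=K^{-6}$.
They serve all $i\in R$ simultaneously.
Suppose that a round starts with error $y$, where $y_R\le\lambda z$ and $\lambda\ge\hat C$.
The certificate also gives $y_R\le\hat C\hat w$.

Fix $i\in R$, let $\nu$ be as in Lemma~\ref{lem:onemore}, and put $t=\mu_i-\nu_i\le y_i$.
Define
\[
\psi(s)=F_i(\mu_R-s\one_i)-\mu_i+T_{ii}s\qquad(0\le s\le\mu_i).
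\]
We have $\nu_i=F_i(\nu_R)$, and $\nu_k=\mu_k-y_k$ for $k\in R\setminus\{i\}$.
Monotonicity of the derivatives gives $F_i(\mu_R-t\one_i)\le\nu_i+\sigma_i(y)$.
Thus $\psi(t)\le\sigma_i(y)-(1-T_{ii})t\le\lambda\sigma_i(z)$.

On the other hand, $\psi$ is convex, $\psi(0)=\psi'(0)=0$, and $\psi''\ge b_i/2$ on $[0,\hat w_i]$ by Lemma~\ref{lem:reg}(b).
Hence
\[
\psi(t)\ge\tfrac14b_i\,t\min(t,\hat w_i)\ge\frac{b_it^2}{4\hat C}.
\]
If $z_i<\hat w_i$, then $\sigma_i(z)=b_iz_i^2$, and the two bounds give $t\le2(\hat C\lambda)^{1/2}z_i$.
If $z_i=\hat w_i$, the same inequality follows from $t\le\hat Cz_i$.
As $\varepsilon\le z_i$, the round ends with $y_R\le3(\hat C\lambda)^{1/2}z$.

In other words, a round replaces $\lambda/(9\hat C)$ by its square root.
We may start with $\lambda=9\hat CK^6$, so $O(\log\log K)$ rounds give $y_R\le18\hat Cz$.
Let $\bar x$ be the point reached.
One further round leads above $X(\bar x_R)-K^{-6}$, and $\mu-X(\bar x_R)\le H(\mu_R-\bar x_R)$.
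From then on, the full error satisfies
\begin{equation}\label{eq:y}
y\le19\hat C\,Hz.
\end{equation}

\textbf{Step 2: the new certificate.}
Choose $i$ as in \eqref{eq:perron} and put $\sigma=\sigma_i(z)$.
By this choice and \eqref{eq:z},
\[
b_iz_i^2\le\sigma\le(1-T_{ii})z_i.
\]
Let $z^\circ=z-z_i\one_i$ and $z'=z^\circ+2z_i\one_i$, and define
\[
w'=X(\mu_R+z'/8)-\mu.
\]
Then $K^{-7}\le Hz/8\le w'\le w\le\mu$, and \eqref{eq:y} gives $y\le152\hat Cw'=608DCw'$.
For $j\in S$, we have $f_j(\mu+w')=\mu_j+w'_j$ by the definition of $X$.

It remains to check coordinate $i$.
Let $E$ be the Hessian form of $F_i$ at $\mu_R$.
For $k\in R$, Lemma~\ref{lem:reg}(b) gives $E[\hat w,\one_k]\le\partial_kF_i(\mu_R+\hat w)-T_{ik}\le T_{ik}$.
So
\[
E[z',z']=4b_iz_i^2+E[4z_i\one_i+z^\circ,z^\circ]\le4\sigma+4E[\hat w,z^\circ]\le8\sigma.
\]
Between $\mu_R$ and $\mu_R+z'/8\le\mu_R+\hat w$, the Hessian is at most $2E$ entrywise.
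Taylor's formula yields
\[
f_i(\mu+w')-\mu_i\le\frac{(Tz')_i}{8}+\frac{E[z',z']}{64}\le\frac{2T_{ii}z_i+2\sigma}{8}\le\frac{z_i}{4}=w'_i.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
Start with $(\emptyset,\mu,1)$ and apply Lemma~\ref{lem:extend} $n-1$ times, each time replacing $K$ by $K^7$.
Let $m=n+\log\log K$ for the original $K$.
Throughout, $\log\log K=O(m)$ and $\log C=O(nm)$, so this takes $O(n^2m^2)$ iterations.
Now $|R|=1$, and Lemma~\ref{lem:onemore} applies with $\nu=\mu$ and accuracy $\min(\varepsilon,1/K)$.
\end{proof}

\subsection{Main Result of Section~\ref{sec:mps}}\label{sec:mpsmain}

We now drop assumption \eqref{eq:H}.
An \emph{extended} arithmetic algorithm may also take square roots, and may load the exact LFP of any feasible rational MPS that it has written on its tape.

\begin{theorem}\label{thm:mps}
Every language decided by a polynomial-time extended arithmetic algorithm is in $\PS$.
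In particular, a termination probability of a pPDA can be compared with a rational in $\PS$.
\end{theorem}
\begin{proof}
\textbf{Step 1: approximating an LFP.}
Let $f$ be a feasible rational MPS of size $s$, and let $k\in\mathbb N$.
We approximate its LFP $\mu$ within $2\cdot2^{-2^k}$ by $\poly(s,k)$ operations, allowing square roots.
Remove the zero coordinates.
By Fact~\ref{fact:sep}, $1/\Lambda\le\mu\le\Lambda$ for a known $\Lambda=2^{2^{\poly(s)}}$.

As $\eta\downarrow0$, the LFP of $(1-\eta)f$ increases to $\mu$, because each finite iterate depends continuously on $\eta$.
Consider those $\eta\in(0,1)$ for which this LFP is at least $\mu-2^{-2^k}$.
Their supremum is positive, and it is definable by a formula of length $\poly(s,k)$ with a bounded number of quantifier blocks.
By Fact~\ref{fact:sep}, a known $\eta=2^{-2^{\poly(s,k)}}$ is among them.
Using repeated squaring, compute the coefficients of
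\[
\tilde f_i(x)=(1-\eta)f_i(x)+\delta\,(1+x_1+\dots+x_n)^2,\qquad\delta=\frac{\eta}{2\Lambda(1+n\Lambda)^2}.
\]
Then $\tilde f(\mu)<\mu$ in every coordinate.
So the LFP $\tilde\mu$ of $\tilde f$ satisfies $\mu-2^{-2^k}\le\tilde\mu<\mu$, and
\[
\tilde f'(\tilde\mu)(\mu-\tilde\mu)\le\tilde f(\mu)-\tilde\mu<\mu-\tilde\mu.
\]
This shows $\rho(\tilde f'(\tilde\mu))<1$.
Thus $\tilde f$ satisfies \eqref{eq:H} with $K=2^{10}/\delta$, and Theorem~\ref{thm:conv} applies.

\textbf{Step 2: approximating a square root.}
Let $2^{-2^k}\le a\le2^{2^k}$.
Binary search on the exponent finds a power of two within a factor $2$ of $\sqrt a$ in $\poly(k)$ operations.
The iteration $t\mapsto(t+a/t)/2$ then doubles the number of correct digits at each step.

\textbf{Step 3: exact simulation.}
Consider an extended computation of length $t$.
Every value that occurs in it is definable by a formula of length $\poly(t)$ with two quantifier blocks.
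So it is zero or has absolute value in $[1/\Lambda',\Lambda']$, where $\Lambda'=2^{2^{\poly(t)}}$.

Run the computation on approximations, testing for zero before each square root.
As long as all errors are below $\Lambda'^{-2}$, each operation enlarges them by a factor of at most $\Lambda'^{O(1)}$, and comparison with $\pm1/(2\Lambda')$ decides each sign test correctly.
It therefore suffices to carry out the extended instructions with error $\Lambda'^{-ct}$ for a suitable constant $c$.
Apply this argument once to remove the LFP instructions by Step 1, and again to remove the square roots by Step 2.
Fact~\ref{fact:abkm} completes the proof.
\end{proof}

\section{Model Checking pVPA against Unambiguous VPA}\label{sec:unamb}

Fix a pVPA $\Delta$ and an unambiguous B\"uchi VPA $\A$ with initial state $s_0$.

\subsection{Blocks}

As in~\cite{WGK23}, the \emph{extended state} of a configuration with state $q$ is $q\bot$ if its stack is $\bot$, and $q$ otherwise.
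Put $\up{q\bot}=1$, and let $V$ be the set of extended states $v$ with $\up v>0$.
Cutting a run at its steps yields a sequence of \emph{blocks}, each leading from one extended state to another.
A block is one of the following:
\begin{itemize}
\item a single internal transition, or a single return transition on $\bot$;
\item a single push, whose symbol then stays on the stack forever;
\item a push followed by a path that ends by popping the pushed symbol.
\end{itemize}
For a finite path $\pi$, let $p(\pi)$ be the product of its transition probabilities.

A run begins with consecutive blocks $\beta_1,\dots,\beta_k$, ending in $v_k$, if and only if it begins with their concatenation and the position reached is a step.
This event has probability $p(\beta_1)\cdots p(\beta_k)\up{v_k}$.
Hence the blocks of a random run are the successive transitions of a Markov chain on $V$, started in $q_0\bot$, in which a block $\beta\colon v\to v'$ has probability
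\begin{equation}\label{eq:block}
P(\beta)=p(\beta)\,\up{v'}/\up v.
\end{equation}
This is the step chain of~\cite{EKM04,WGK23} with its edges refined into blocks.
We henceforth consider only blocks with $p(\beta)>0$ and both ends in $V$.

A run of $\A$ on the labels of a block never reads a symbol pushed in an earlier block.
So runs on an infinite sequence of blocks are just concatenations of runs on the individual blocks.
Form a graph whose \emph{nodes} are pairs $(v,s)$ of $v\in V$ and a state $s$ of $\A$.
It has an edge $(v,s)\to(v',s')$ if $\A$ can move from $s$ to $s'$ on some block $v\to v'$.
The edge is \emph{accepting} if some such run visits an accepting state.
Given $V$, pushdown reachability yields this graph in polynomial time.

Keep only the nodes that are reachable from $(q_0\bot,s_0)$ and can reach a cycle with an accepting edge.
This preserves all accepting runs, and we may assume that the initial node is kept.
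For $\beta\colon v\to v'$, let $N_\beta(s,s')$ be the number of runs of $\A$ on $\beta$ from $s$ to $s'$, where $(v,s)$ and $(v',s')$ range over the kept nodes.

Every product $N_{\beta_1}\cdots N_{\beta_k}$ along consecutive blocks is a $0/1$ matrix.
Indeed, two runs between the same kept nodes would extend to two accepting runs on one word.
For the same reason, a kept node has at most one accepting run on any infinite sequence of blocks.
Define the \emph{moment matrices}
\begin{align*}
W\bigl((v,s),(v',s')\bigr)&=\sum_{\beta\colon v\to v'}P(\beta)\,N_\beta(s,s'),\\
W_2\bigl((v,s,\bar s),(v',s',\bar s')\bigr)&=\sum_{\beta\colon v\to v'}P(\beta)\,N_\beta(s,s')\,N_\beta(\bar s,\bar s').
\end{align*}
All powers of $W$ and $W_2$ have entries at most $1$.
Moreover, $W$ is the submatrix of $W_2$ with $s=\bar s$ and $s'=\bar s'$.

\subsection{Acceptance Probabilities from Second Moments}

The next lemma holds for any positive block probabilities $P$ that sum to one at each $v\in V$, not only for those in \eqref{eq:block}.

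\begin{lemma}\label{lem:moment}
The acceptance probability can be computed from $W_2$ and the set of accepting edges by solving polynomially many linear systems.
This takes polynomially many arithmetic operations, and polynomial time if $W_2$ is rational and given in binary.
\end{lemma}
\begin{proof}
For a node $d=(v,s)$, let $z(d)$ be the probability that the chain started in $v$ produces a sequence with an accepting run from $s$.
As that run is unique,
\begin{equation}\label{eq:cond}
\PP(\text{acceptance from }d\mid\beta_1,\dots,\beta_k)=\sum_{s'}(N_{\beta_1}\cdots N_{\beta_k})(s,s')\;z(v_k,s').
\end{equation}
In particular, $z=Wz$.

We have $\rho(W)\le1$.
Call a strongly connected component $\C$ \emph{recurrent} if $\rho(W_{\C\C})=1$, or equivalently if $I-W_{\C\C}$ is singular.
The submatrix of $W$ on the non-recurrent nodes has spectral radius below $1$.
So $z=Wz$ determines $z$ from its values on the recurrent components.

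Fix a recurrent $\C$.
It cannot reach another recurrent component, since some entry of $W^k$ would then be unbounded in $k$.
Therefore $z$ vanishes on all nodes outside $\C$ that are reachable from $\C$.
By the Perron--Frobenius theorem, $z=\alpha g$ on $\C$, where $\alpha\ge0$ and $g$ is a positive solution of $g=W_{\C\C}\,g$.
Extend $g$ by zero.

If $\C$ has no accepting edge, then an accepting run from $\C$ must move to a node where $z$ vanishes.
Hence $\alpha=0$.
Otherwise, fix $d=(v,s)\in\C$ and consider
\[
Y_k=\sum_{s'}(N_{\beta_1}\cdots N_{\beta_k})(s,s')\;g(v_k,s').
\]
This is a bounded martingale with mean $g(d)>0$.
With positive probability its limit is positive, and then K\H{o}nig's lemma provides an infinite run from $d$ inside $\C$.

Now count in $W_{\C\C}$ only the runs that avoid accepting states.
This strictly decreases an entry of an irreducible matrix, so the spectral radius drops below $1$.
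Almost surely, then, no run stays in $\C$ while avoiding accepting states from some block onward.
We conclude that $\alpha>0$.

By \eqref{eq:cond} and L\'evy's zero--one law, $\alpha Y_k$ converges almost surely to the indicator of acceptance from $d$.
An indicator equals its square, so $\alpha^2\lim_k\EE[Y_k^2]=\alpha g(d)$.
Put $g_2(v',s',\bar s')=g(v',s')\,g(v',\bar s')$.
Then $\EE[Y_k^2]=(W_2^kg_2)(v,s,s)$.
Since the powers of $W_2$ are bounded, their Ces\`aro averages converge to the projection $\Pi$ onto $\ker(I-W_2)$ along $\operatorname{im}(I-W_2)$.
Thus
\[
\alpha=\frac{g(d)}{(\Pi g_2)(v,s,s)}.
\]
The quantities $g$, $\Pi g_2$ and finally $z(q_0\bot,s_0)$ are all obtained by Gaussian elimination.
\end{proof}

\subsection{Computing the Moments}

Let $\theta=(q,Z,q')$ with $Z\neq\bot$.
A \emph{$\theta$-path} is a path of positive probability from $qZ\bot$ to $q'\bot$ that meets a bottom configuration only at its end.
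For $\kappa=(s,Y,s')$, let $n_\pi(\kappa)$ be the number of runs of $\A$ from $sY\bot$ to $s'\bot$ on the labels of such a path $\pi$.
Put
\[
m_\pi(\kappa,\bar\kappa)=n_\pi(\kappa)\,n_\pi(\bar\kappa),\qquad x(\theta,\kappa,\bar\kappa)=\sum_{\theta\text{-paths }\pi}p(\pi)\,m_\pi(\kappa,\bar\kappa).
\]

\begin{lemma}\label{lem:W2}
For the probabilities \eqref{eq:block}, an extended arithmetic algorithm computes $V$ and $W_2$ in polynomial time.
\end{lemma}
\begin{proof}
The diverge probabilities, and so $V$, come from the MPS for the return probabilities.

A $\theta$-path $\pi$ is, in a unique way, a single pop, an internal transition followed by one shorter path of the same kind, or a push followed by two such paths $\pi_1,\pi_2$.
The runs of $\A$ split accordingly.
In the last case, for example,
\[
n_\pi(s,Y,s')=\sum n_{\pi_1}(t,Y',t')\,n_{\pi_2}(t',Y,s'),
\]
summed over all $t'$ and all transitions from $s$ to $t$ that read the label of $q$ and push $Y'$.
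So $m_\pi$ is a constant, linear or bilinear function of the vectors of the parts.
Its coefficients are non-negative integers that depend only on the first transition.
Summing over paths gives a rational MPS of polynomial size.
Its $j$-th iterate accounts for the paths of decomposition depth at most $j$, so its LFP over $[0,\infty]$ is $x$.
The entries of $W_2$ are affine functions of $x$, with non-negative coefficients given by \eqref{eq:block}.

Call a variable \emph{relevant} if it is non-zero and an entry of $W_2$ depends on it through a chain of monomials in non-zero variables.
The relevant variables can be found in polynomial time, and they form a closed subsystem once the zero variables are deleted.
If $x(\theta,\kappa,\bar\kappa)$ is relevant, then this chain embeds any $\theta$-path $\pi$ in a block $\beta$ such that
\[
m_\pi(\kappa,\bar\kappa)\le N_\beta(s,s')\,N_\beta(\bar s,\bar s')\le1
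\]
for suitable kept nodes.
Hence $x(\theta,\kappa,\bar\kappa)\le[qZ{\downarrow}q']\le1$, and the subsystem is feasible.
\end{proof}

\begin{lemma}\label{lem:rational}
Given $V$, one can compute in polynomial time a rational matrix that equals $W_2$ for some positive block probabilities $P'$.
Moreover, acceptance is almost sure under $P'$ if and only if it is almost sure under $P$.
\end{lemma}
\begin{proof}
For each $\theta$, restrict the vectors $m_\pi$ to the relevant coordinates and prepend a coordinate $1$.
By the previous proof, these are $0/1$ vectors, and they are generated by constant, linear and bilinear rules.
Maintain a linearly independent list of them for each $\theta$.
Apply the rules to listed vectors, and add any result outside the current span.
This ends after polynomially many additions.
By multilinearity and induction on paths, the final lists span all the vectors.

For $v\in V$, a block $\beta$ starting in $v$ contributes a $0/1$ array $m_\beta$, weighted by $P(\beta)$, to the rows $(v,\cdot,\cdot)$ of $W_2$.
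Take all single-transition blocks from $v$, and all blocks from $v$ that consist of a push and a listed path.
Their arrays affinely span the finite set of all $m_\beta$ for this $v$.
Let $a$ be the average of these polynomially many arrays.

Then $a$ lies in the relative interior of the convex hull of all the $m_\beta$.
So it is a convex combination of all of them with strictly positive weights.
Splitting each weight among the blocks with that array defines $P'$.
Only the arrays $a$ need to be computed, as they are the rows of the new matrix.

Finally, let the \emph{type} of a block consist of its two ends, the matrix $N_\beta$, and the information which of the counted runs visit an accepting state.
There are finitely many types, and acceptance is an $\omega$-regular property of the sequence of types.
Whether such a property holds almost surely in a finite Markov chain depends only on which transitions have positive probability~\cite[Chapter 10]{BK08}.
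\end{proof}

\subsection{Main Result of Section~\ref{sec:unamb}}

\begin{theorem}\label{thm:unamb}
Quantitative model checking of pVPA against unambiguous B\"uchi VPA is in $\PS$.
Qualitative model checking takes polynomial time once the states $q$ of the pVPA with $\up q>0$ are known.
\end{theorem}
\begin{proof}
For the first claim, combine Lemmas~\ref{lem:moment} and~\ref{lem:W2} with Theorem~\ref{thm:mps}.
For the second, apply Lemma~\ref{lem:moment} to the matrix from Lemma~\ref{lem:rational}.
\end{proof}

If the pVPA has only one stack symbol besides $\bot$, then $\up q>0$ is decidable in polynomial time~\cite[Theorem 4]{BEKK13}.
This gives the following extension of the one-counter result of~\cite{WGK23}.

\begin{corollary}
Qualitative model checking of probabilistic visibly one-counter automata against unambiguous B\"uchi VPA is in $\mathsf P$.
\end{corollary}

\section{Model Checking against DVPA, B\"uchi VPA and CaRet}\label{sec:caret}

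All remaining specifications translate into unambiguous automata.

\begin{lemma}\label{lem:dvpa}
A stair-parity DVPA can be converted in polynomial time into an equivalent unambiguous B\"uchi VPA.
\end{lemma}
\begin{proof}
Simulate the DVPA, and guess at each call whether it will be matched.
A bit in the state records whether some call guessed to be matched is still open, and its previous value is saved on the stack.
A call may be guessed unmatched only when the bit is $0$, and it then pushes a symbol that cannot be popped.
Exactly one sequence of guesses gives an infinite run in which the bit is $0$ infinitely often, namely the correct one.
On that run, the bit is $0$ precisely at the steps.

Treat position $0$ as having priority $-1$.
Once during the run, when leaving a step, the automaton commits to an even priority $k$ larger than the priority of that step.
Afterwards it blocks at steps of priority below $k$, and its accepting states are those with bit $0$ and priority $k$.
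A run is accepting if and only if its guesses are correct, $k$ is the least priority seen at infinitely many steps, and the commitment occurs at the last step of smaller priority.
There is one such run if the DVPA accepts, and none otherwise.
\end{proof}

The next construction treats one connective at a time, as Gastin and Kuske~\cite{GK03} did for MSO-definable temporal logics.

\begin{lemma}\label{lem:caret}
A CaRet formula $\varphi$ can be converted into an equivalent unambiguous B\"uchi VPA with $2^{O(|\varphi|)}$ states and stack symbols, in time polynomial in this number and the alphabet size.
\end{lemma}
\begin{proof}
For each connective $O$, consider the fixed formula $\square^g(p_0\leftrightarrow O(p_1,p_2))$, where $\square^g$ means ``at all positions'' and $p_2$ is omitted if $O$ is unary.
By Facts~\ref{fact:caret} and~\ref{fact:det} and Lemma~\ref{lem:dvpa}, it has an unambiguous B\"uchi VPA $\A_O$ of constant size.

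The automaton for $\varphi$ guesses at each position a truth value for each subformula.
It checks the atomic values against the input, and checks that $\varphi$ is true at position $0$.
For each compound subformula, it runs a copy of the appropriate $\A_O$ on the guessed values of that subformula and its arguments.
The copies push and pop simultaneously, so they share one stack of tuples.
A deterministic round-robin counter combines their B\"uchi conditions.

By induction on subformulae, all copies can accept only if all guesses are the true values.
For those values, each copy has exactly one accepting run.
\end{proof}

The proof applies equally to any logic with finitely many connectives whose graphs are $\omega$-VPL.
An example is the first-order complete logic NWTL$^+$~\cite{AAB07}.

\begin{theorem}\label{thm:upper}
All upper bounds in Table~\ref{tab:res} hold.
\end{theorem}
\begin{proof}
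The first two rows follow from Theorem~\ref{thm:unamb} and Lemma~\ref{lem:dvpa}.
For a B\"uchi VPA or a CaRet formula, we obtain an unambiguous automaton in exponential time, by Fact~\ref{fact:det} and Lemma~\ref{lem:dvpa}, or by Lemma~\ref{lem:caret}.
Only the letters that label states of $\Delta$ are needed.
Theorem~\ref{thm:unamb} now places the quantitative problems in $\ES$.
For the qualitative problems it requires, besides exponential time, only the tests $\up q>0$.
These concern $\Delta$ alone and are in $\PS\subseteq\EXPTIME$.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

Qualitative model checking is $\EXPTIME$-hard already for finite-state B\"uchi automata and for LTL~\cite{EY12}, as noted for pVPA in~\cite{WGK23}.
We derive the other lower bounds from a normal form for oracle computations.

A \emph{layered circuit} has layers $0,\dots,H$.
Each gate in layer $0$ has value $0$ or $1$.
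Every other gate $g$ has children $g_1,\dots,g_4$ in the preceding layer, and
\[
\val(g)=\val(g_1)\val(g_2)+\val(g_3)\val(g_4).
\]
Two gates $g^+,g^-$ of layer $H$ are designated, with positive values $N^+,N^-$.

\begin{lemma}\label{lem:normal}
For $L\in\PS$, one can compute from an input $x$, in polynomial time, a layered circuit such that $x\in L$ if and only if $N^+\ge N^-$.
For $L\in\ES$, there is such a circuit whose gates have names of polynomial length.
The names of $g^\pm$, and the children or layer-$0$ value of a named gate, are computable in polynomial time given $x$.
\end{lemma}
\begin{proof}
Take the computation tableau of the oracle machine and write its Boolean gates as polynomials.
We may assume that a query is a list of instructions given by selector bits, one for each choice of operation and operands.
Attach to each time step a universal evaluator, in which the value of an instruction is the sum of all candidate results multiplied by their selector bits.
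The oracle's answer is then a gate $[a>0]\in\{0,1\}$.
This yields a regularly wired circuit with $T$ gates, where $T$ is polynomial in the running time, and with output $0$ or $1$.
All its values are integers of absolute value at most $\Lambda=2^{2^T}$.

We remove the gates $[a>0]$ by rational approximation of the sign function, a classical device (cf.~\cite{New64}).
Let $\chi(t)=2t/(1+t^2)$ and $\Lambda_j=2^{2^j}$.
The map $t\mapsto\Lambda_j\chi(t)$ preserves signs, and sends absolute values in $[\Lambda_j^{-2},\Lambda_j^2]$ into $[\Lambda_j^{-1},\Lambda_j]$.
Applying it for $j=T,\dots,0$ brings any $|t|\in[\Lambda^{-2},\Lambda^2]$ into $[1/2,2]$.
Since $\chi$ is odd and
\[
\frac{1-\chi(t)}{1+\chi(t)}=\Bigl(\frac{1-t}{1+t}\Bigr)^2,
\]
another $O(T)$ applications of $\chi$ give a number $\widetilde{\operatorname{sgn}}(t)$ within $(3\Lambda)^{-T-1}$ of the sign of $t$.

Replace $[a>0]$ by $(1+\widetilde{\operatorname{sgn}}(2a-1))/2$.
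An arithmetic gate enlarges errors by a factor of at most $3\Lambda$.
By induction, all errors stay below $1/4$, so every argument of $\widetilde{\operatorname{sgn}}$ has the correct sign and lies in the required range.
All divisors are positive, so we can carry numerators and positive denominators separately.
The test whether the output is at least $1/2$ becomes a test whether a $\{+,-,\times\}$-circuit has a non-negative value.

Finally, represent each value as a difference $a^+-a^-$ of natural numbers.
Sums, differences and products of such pairs take the form allowed in a layered circuit, provided that every layer contains the constants $0$ and $1$.
Use one layer per operation, copy all other values forward, and add $1$ to both outputs.
Each transformation replaces a gate by a fixed pattern indexed by counters.
Hence the wiring remains computable in time polynomial in $|x|$ and $\log T$.
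\end{proof}

In particular, $\PosSLP$ is many-one complete for $\PS$.
The next reduction is essentially the $\PosSLP$-hardness argument of~\cite{EY09}, which we include for completeness.

\begin{theorem}\label{thm:lowP}
Almost-sure reachability in pVPA is $\PS$-hard.
\end{theorem}
\begin{proof}
Introduce a procedure for each gate of the circuit.
In layer $0$ it returns the value of the gate as a Boolean.
Otherwise it picks one of the two products uniformly, calls both factors, and returns the conjunction of the results.
A gate $g$ of layer $j$ returns true with probability $\val(g)/2^{2^j-1}$.

The main program pushes a marker, and then repeatedly calls $g^+$ or $g^-$ with equal probability.
If $g^+$ returns true, it pops a marker, and if $g^-$ returns true, it pushes one.
The number of markers performs a lazy random walk whose down and up probabilities are in the ratio $N^+:N^-$.
It reaches zero almost surely if and only if $N^+\ge N^-$.
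\end{proof}

Reachability is expressed by a two-state deterministic automaton, so this settles the first two rows of Table~\ref{tab:res}.
Together with Theorem~\ref{thm:mps}, it also shows that the termination problem of pPDA is many-one equivalent to $\PosSLP$.

\begin{theorem}\label{thm:lowE}
Quantitative model checking of pVPA is $\ES$-hard, both for LTL and for finite-state B\"uchi automata.
\end{theorem}
\begin{proof}
Take the exponential circuit of Lemma~\ref{lem:normal}.
A \emph{record} is a bit string $(g,a,b,g',g'')$, where $a,b$ are single bits and the other entries have the length of a gate name.
It is \emph{valid} in two cases:
\begin{itemize}
\item $a=0$, the gate $g$ is in layer $0$ and has value $1$, and $b,g',g''$ are all zero;
\item $a=1$, the gate $g$ is in a higher layer, and $g',g''$ are the factors of its product selected by $b$.
\end{itemize}
Validity is decidable in polynomial time.
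The usual encoding of a Boolean circuit by clauses therefore gives clauses $C_1,\dots,C_k$, over the record and polynomially many auxiliary bits, with the following property.
A valid record has exactly one satisfying extension, and an invalid record has none.

\textbf{The pVPA.}
It first draws $j\in\{0,\dots,k\}$ uniformly and announces it by a label.
It pushes the bits of $g^-$ if $j=0$, and those of $g^+$ otherwise.
Then it works in \emph{rounds} until no name is left on the stack, whereupon it enters a sink.

A round pops a name $g$ and prints it.
It then prints uniformly random values for the rest of a record and for the auxiliary bits.
If $a=1$, the bits of $g'$ and $g''$ are pushed as they are printed, in the order needed for popping them later.
Each round carries a start marker and prints each bit at a fixed offset from it.
This pVPA has polynomial size.

Say that $C_i$ \emph{holds} in a run if every round satisfies it.
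All clauses hold if and only if the run spells out, depth first, a parse tree of the root gate whose leaves all have value $1$.
By induction on layers, a gate $g$ has exactly $\val(g)$ such trees.
For $g^+$ and $g^-$, each tree takes $2^{H+1}-1$ rounds, and each round uses the same number of random bits.
Given $j$, all these trees thus have one and the same probability $p>0$.

\textbf{The specification.}
Let $\Psi$ state that either
\begin{itemize}
\item $j=0$ and some clause fails, or
\item $j\ge1$, and $C_j$ holds or some $C_i$ with $i<j$ fails.
\end{itemize}
Both ``$C_i$ holds'' and its negation have LTL formulae and B\"uchi automata of polynomial size.
The property $\Psi$ is a union of polynomially many such conditions, each guarded by the value of $j$.
So it also has a formula and an automaton of polynomial size.

For $j\ge1$, the property $\Psi$ is violated exactly when $C_j$ is the first clause that fails.
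The distribution of the rounds is the same for all $j\geq1$, so these conditional probabilities sum to $1-pN^+$.
For $j=0$, the probability of violating $\Psi$ is $pN^-$.
Hence
\[
\PP(\Psi)=\frac{k+p\,(N^+-N^-)}{k+1},
\]
which is at least $k/(k+1)$ if and only if $N^+\ge N^-$.
\end{proof}

Theorems~\ref{thm:upper}, \ref{thm:lowP} and~\ref{thm:lowE}, with the $\EXPTIME$-hardness recalled above, prove Theorem~\ref{thm:main}.

\section{Conclusion}

We have matched upper and lower bounds for all the model checking problems studied in~\cite{WGK23}.
Checking CaRet is no harder than checking LTL, either qualitatively or quantitatively.
The numerical difficulty of recursive probabilistic programs is exactly that of evaluating arithmetic circuits.

Two questions remain.
By bisection, our upper bounds also cover approximation of the satisfaction probability.
Our $\ES$ lower bound, however, relies on extremely small differences, so additive approximation for CaRet may be easier.
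It would also be interesting to know whether a rounded version of the pivot iteration is useful in practice on nearly critical programs.

\end{document}
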